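\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,mathtools}
\usepackage{hyperref}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\mr}{\mathbb{R}}
\newcommand{\mt}{\mathbb{T}^n}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\data}{\operatorname{data}}

\begin{document}
\title[Calder\'on--Zygmund estimates and the sharp gap bound]{Calder\'on--Zygmund estimates and the sharp gap bound for bounded solutions of nonuniformly parabolic problems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
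We prove Calder\'on--Zygmund estimates for bounded weak solutions to nonuniformly parabolic equations
$$
u_t-\dv\cA(x,t,Du)=-\dv\left(|F|^{p-2}F\right)
$$
with $(p,q)$-growth. The coefficients are $\alpha$-H\"older continuous in space and measurable in time, and the ellipticity ratio may be unbounded at every point. For all $p>1$ and $s>1$, we show that $|F|^p\in L^s_{\rm loc}$ implies $|Du|^p\in L^s_{\rm loc}$ provided that
$$
q\le p+\alpha .
$$
In the same range we obtain the estimate for the full energy density of degenerate parabolic double phase equations. An example shows that the gap bound is optimal for every $p$ and in every dimension.
\end{abstract}
\maketitle

\section{\bf Introduction}\label{sec1}
This paper deals with scalar parabolic equations with data in divergence form,
\begin{equation}\label{eq:main}
u_t-\dv\cA(z,Du)=-\dv G\qquad\text{in }\ \Omega_T:=\Omega\times(0,T),
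\end{equation}
where $z=(x,t)$ and $\Omega\subset\mr^n$, $n\ge1$, is open and bounded. The field $\cA(x,t,\xi)$ is measurable in $t$, continuous in $(x,\xi)$, monotone in $\xi$, and of class $C^1$ in $\xi$ for $|\xi|>1$. We assume that
\begin{equation}\label{cond:A}
\left\{\begin{aligned}
&(\cA(z,\xi)-\cA(z,\zeta))\cdot(\xi-\zeta)\ge\nu(|\xi|+|\zeta|)^{p-2}|\xi-\zeta|^2,\\
&|\cA(z,\zeta)|\le L(1+|\zeta|)^{q-1},\\
&|\cA(x,t,\xi)-\cA(y,t,\xi)|\le L|x-y|^\alpha|\xi|^{q-1},\\
&|\partial_\xi\cA(x,t,\xi)-\partial_\xi\cA(y,t,\xi)|\le L|x-y|^\alpha|\xi|^{q-2}
\end{aligned}\right.
\end{equation}
for all $x,y\in\Omega$, $t\in(0,T)$ and $\xi,\zeta\in\mr^n$ with $|\xi|>1$. Here $1<p\le q$, $0<\alpha\le1$ and $0<\nu\le L$. A typical example is
\begin{equation}\label{eq:aniso}
u_t-\dv\left(|Du|^{p-2}Du\right)-\sum_{i=1}^nD_i\left(a_i(z)|D_iu|^{q_i-2}D_iu\right)=-\dv\left(|F|^{p-2}F\right),
\end{equation}
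with $2\le p\le q_i\le q$ and bounded coefficients $a_i\ge0$ which are $\alpha$-H\"older continuous in $x$. Another one is the double phase equation
\begin{equation}\label{eq:dp}
u_t-\dv\left(|Du|^{p-2}Du+a(z)|Du|^{q-2}Du\right)=-\dv\left(|F|^{p-2}F+a(z)|F|^{q-2}F\right).
\end{equation}
The Calder\'on--Zygmund problem asks whether $Du$ is as integrable as $F$.

For elliptic problems with $p$-growth, the answer goes back to Iwaniec \cite{I}, DiBenedetto-Manfredi \cite{DiM} and Caffarelli-Peral \cite{CP}. For the elliptic version of \eqref{eq:dp}, Colombo-Mingione \cite{CM16} and De Filippis-Mingione \cite{DM20} have proved that
\begin{equation}\label{eq:CZ}
H(\cdot,|F|)\in L^s_{\rm loc}\ \Longrightarrow\ H(\cdot,|Du|)\in L^s_{\rm loc}\qquad\text{for every } s>1,
\end{equation}
where $H(\cdot,\varkappa):=\varkappa^p+a(\cdot)\varkappa^q$, under the gap bound
\begin{equation}\label{cond:ell}
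\frac qp\le1+\frac\alpha n .
\end{equation}
For bounded minimizers the relevant bound is $q\le p+\alpha$, see \cite{CM15,CM16} and the counterexamples in \cite{ELM}. All these results use that the operator is uniformly elliptic once its coefficients are frozen. This property fails for \eqref{eq:aniso} and for general operators with $(p,q)$-growth in the sense of Marcellini \cite{Ma}, whose ellipticity ratio may grow like $|\xi|^{q-p}$ at each point. Schauder theory for such elliptic problems is due to De Filippis-Mingione \cite{DM23,DM25}. They also showed in \cite[Theorem 2]{DM25} that, when $F=0$, $p\le n$ and
$$
q<p+\alpha\min\left\{1,\frac p2\right\},
$$
the gradient of a bounded relaxed minimizer is locally integrable to every power. As far as we know, a Calder\'on--Zygmund theory for this class has been missing, even for autonomous elliptic equations.

In the parabolic setting, Calder\'on--Zygmund estimates were obtained by Acerbi-Mingione \cite{AM} for $p$-growth and by Oh-Ok \cite{OO} for Orlicz growth. For general $(p,q)$-growth, gradient bounds with differentiable coefficients are found in \cite{BDM,DF}. For degenerate double phase systems, Kim-Kinnunen-Moring \cite{KKM} proved higher integrability, and W.~Kim \cite{K} proved estimates of the type \eqref{eq:CZ}, when
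\begin{equation}\label{cond:Kim}
a(\cdot)\in C^{\alpha,\frac\alpha2}(\Omega_T)\quad\text{and}\quad q\le p+\frac{2\alpha}{n+2}.
\end{equation}
B.~Kim and Oh \cite{KO} reached the range $q\le p+\alpha$ for bounded solutions; see also \cite{CGK,Oh,SS}. Their result gives $H(\cdot,|Du|)\in L^{1+\varepsilon}_{\rm loc}$ for a small $\varepsilon>0$, and does not address \eqref{eq:CZ}.

We work with the following notion of solution.
\begin{definition}\label{def:sol}
Let $G\in L^1_{\rm loc}(\Omega_T,\mr^n)$. We call $u\in L^p_{\rm loc}(0,T;W^{1,p}_{\rm loc}(\Omega))$ a weak solution to \eqref{eq:main} if $\cA(\cdot,Du)\in L^1_{\rm loc}$, the equation holds in the sense of distributions, and at least one of the following is true:
\begin{itemize}
\item[(i)] $Du\in L^q_{\rm loc}(\Omega_T,\mr^n)$;
\item[(ii)] each $\cA(z,\cdot)$ is the gradient of an even function, and $\cA(\cdot,Du)\cdot Du\in L^1_{\rm loc}(\Omega_T)$.
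\end{itemize}
\end{definition}
Condition (i) is the integrability assumed in \cite{BDM,KO}, and we use it only qualitatively. For \eqref{eq:aniso} and \eqref{eq:dp}, condition (ii) just says that $u$ has locally finite energy.

Our first result concerns the general equation, under the assumptions
\begin{equation}\label{cond:I}
u\in L^\infty(\Omega_T),\quad \alpha\in(0,1)\quad\text{and}\quad 1<p\le q\le p+\alpha .
\end{equation}
We abbreviate $\data_{\rm I}:=(n,p,q,\alpha,\nu,L)$, and write $Q_r(z_0):=B_r(x_0)\times(t_0-r^2,t_0+r^2)$.

\begin{theorem}\label{thm:I}
Let $u$ be a weak solution to \eqref{eq:main} with $G=|F|^{p-2}F$, and suppose that \eqref{cond:A} and \eqref{cond:I} hold. If $|F|^p\in L^s_{\rm loc}(\Omega_T)$ for some $s\in(1,\infty)$, then $|Du|^p\in L^s_{\rm loc}(\Omega_T)$. Moreover,
$$
\iint_{Q_r(z_0)}|Du|^{ps}\,dz\le C\iint_{Q_{2r}(z_0)}\left[|F|^{ps}+|Du|^p+1\right]dz
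$$
whenever $Q_{2r}(z_0)\Subset\Omega_T$, where $C=C(\data_{\rm I},s,r,\|u\|_{L^\infty(\Omega_T)})$.
\end{theorem}

Taking $u$, $\cA$ and $F$ independent of time gives the corresponding theorem for nonuniformly elliptic equations. If $\cA$ does not depend on $x$, the last two conditions in \eqref{cond:A} are void and every $q<p+1$ is allowed.

For the double phase equation we can estimate the whole energy density $H(z,\varkappa)=\varkappa^p+a(z)\varkappa^q$. Here we assume that
\begin{equation}\label{cond:II}
u\in L^\infty(\Omega_T),\quad 0\le a(\cdot)\in C^{\alpha,\frac\alpha p}(\Omega_T)\quad\text{and}\quad 2\le p<q\le p+\alpha
\end{equation}
for some $\alpha\in(0,1]$. The condition on $a$ means that $a$ is bounded and
$$
|a(x,t)-a(y,\tau)|\le[a]\left(|x-y|^\alpha+|t-\tau|^{\frac\alpha p}\right).
$$
It is satisfied by every $a\in C^{\alpha,\frac\alpha2}(\Omega_T)$. We set $\data_{\rm II}:=(n,p,q,\alpha,[a],\|a\|_{L^\infty(\Omega_T)})$.

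\begin{theorem}\label{thm:II}
Let $u$ be a weak solution to \eqref{eq:dp}, and suppose that \eqref{cond:II} holds. If $H(\cdot,|F|)\in L^s_{\rm loc}(\Omega_T)$ for some $s\in(1,\infty)$, then $H(\cdot,|Du|)\in L^s_{\rm loc}(\Omega_T)$. Moreover,
$$
\iint_{Q_r(z_0)}H(z,|Du|)^s\,dz\le C\iint_{Q_{2r}(z_0)}\left[H(z,|F|)^s+H(z,|Du|)+1\right]dz
$$
whenever $Q_{2r}(z_0)\Subset\Omega_T$, where $C=C(\data_{\rm II},s,r,\|u\|_{L^\infty(\Omega_T)})$.
\end{theorem}

The gap bound cannot be enlarged in either theorem.

\begin{theorem}\label{thm:sharp}
Let $n\ge1$, $p>1$, $\alpha\in(0,1]$ and $q>p+\alpha$. There exist a bounded continuous coefficient $a\ge0$, $\alpha$-H\"older continuous in $x$ uniformly in $t$, and a bounded weak solution $u$ to \eqref{eq:dp} with $F=0$, such that $|Du|\in L^q(\Omega_T)$ but $|Du|^p\notin L^s_{\rm loc}(\Omega_T)$ for some finite $s$. If $p\ge2$, then in addition $a\in C^{\alpha,\frac\alpha p}(\Omega_T)$.
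\end{theorem}

When $p>n$, the elliptic range \eqref{cond:ell} is larger than $q\le p+\alpha$, so Theorem \ref{thm:sharp} exhibits a purely parabolic obstruction. We also point out that our method is scalar and needs bounded solutions, whereas \cite{K} covers systems and unbounded solutions in the smaller range \eqref{cond:Kim}.

Our starting point is the key observation of Kim-Oh \cite[Lemma 3.1]{KO}, which has an elliptic precursor in \cite{CM15}. For a bounded solution, a stopping time cylinder on which the gradient has size $\lambda$ has radius $\rho\lesssim\lambda^{-1}$. Hence the oscillation of the coefficients on it costs only
\begin{equation}\label{eq:key}
\rho^\alpha\lambda^q\le(\rho\lambda)^\alpha\lambda^p\lesssim\lambda^p .
\end{equation}
Two difficulties arise in our setting. First, localizing the equation to such small cylinders brings in the unbounded ellipticity ratio. Second, large exponents $s$ require the constant in \eqref{eq:key} to be small, also when $q=p+\alpha$.

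To deal with the first one, we replace the stopping time argument by a projection. On each time slice, let $v$ be the $\lambda$-Lipschitz function closest to $u$. The set $\{u\ne v\}$ is then covered, up to a null set, by transport rays along which $v$ has slope $\lambda$. These rays take the place of the stopping time cylinders. Their length is at most $2\|u\|_{L^\infty}/\lambda$, exactly as in \cite{KO}, but no cut-off at this scale is needed. To deal with the second difficulty, we measure the distance from $u$ to $v$ by a function growing like $e^{k|u-v|}$. For bounded solutions this changes only the constants, and it makes $\rho\lambda$ of order $1/k$ in an averaged sense.

Several ingredients have a history. Lipschitz truncations originate in \cite{AF} and were used as test functions in \cite{Le,KL}. The link between gradient constraints and optimal transport is familiar from sandpile models, see \cite{EFG}. Lemma \ref{lem:five} is a version, for monotone fields with variable coefficients, of the five gradients inequality of De Philippis-M\'esz\'aros-Santambrogio-Velichkov \cite{DMSV}; see also \cite{DMR}. We prove it by Bernstein's method and a resolvent argument in the spirit of Brezis-Stampacchia \cite{BS}.

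Section \ref{sec2} fixes the notation. The truncation is constructed in Section \ref{sec3}, and two inequalities for it are proved in Section \ref{sec4}. In Section \ref{sec5} they are combined into a decay estimate between consecutive levels. Theorems \ref{thm:I} and \ref{thm:II} follow in Subsection \ref{sub61}, and Theorem \ref{thm:sharp} in Subsection \ref{sub62}.

\section{\bf Preliminaries}\label{sec2}
We prove Theorems \ref{thm:I} and \ref{thm:II} together and refer to their settings as Case I and Case II. In Case I we put $a\equiv0$, so that $H(z,\varkappa)=\varkappa^p$. Increasing $q$ in Case I and decreasing $\alpha$ in Case II, we may assume that
$$
q=p+\alpha .
$$
Condition (i) of Definition \ref{def:sol} always refers to the original exponent $q$. In Case II the field $\cA(z,\xi)=|\xi|^{p-2}\xi+a(z)|\xi|^{q-2}\xi$ satisfies \eqref{cond:A}, and every weak solution satisfies (ii). In both cases $|G|=H(z,|F|)/|F|$ and
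\begin{equation}\label{eq:mono}
(\cA(z,\xi)-\cA(z,\zeta))\cdot(\xi-\zeta)\ge\frac1c\,H(z,|\xi|+|\zeta|)\frac{|\xi-\zeta|^2}{(|\xi|+|\zeta|)^2}\qquad\text{for }|\xi|>1 .
\end{equation}
We write $\sigma:=\cA(z,Du)$ and $U:=\|u\|_{L^\infty(\Omega_T)}$.

The proof involves parameters $N\ge1$, $\delta\in(0,1)$ and $k\ge1$, and a level $\Lambda\ge1$. Constants denoted by $c$ depend only on $\data_{\rm I}$ or $\data_{\rm II}$, and $c_\delta$ may also depend on $\delta$. Constants denoted by $C$ may depend in addition on $N,k,s,r$ and $U$. None of them depends on $\Lambda$.

Fix $Q:=Q_{2r}(z_0)\Subset\Omega_T$, assume $x_0=0$, and let $B:=B_{2r}(0)$. We regard $B$ as a subset of the torus $\mt:=\mr^n/(8r\mathbb Z)^n$. Define $\Pi(x):=x$ for $|x|\le2r$ and $\Pi(x):=(4r-|x|)_+x/|x|$ elsewhere in $[-4r,4r]^n$. This is a $1$-Lipschitz map from $\mt$ to $\overline B$. Composing with $\Pi$, we may suppose that $\cA$ and $a$ are defined for all $x\in\mt$, with the same structure constants and the same values over $B$. We also extend $a$ to all $t\in\mr$, constantly outside $(0,T)$. Spatial integrals without a domain are taken over $\mt$, and space-time integrals without a domain over $Q$. Finally, $\varphi\in C_0^\infty(B_1)$ is a standard mollifier.

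For a level $\Lambda\ge1$ we put $\ell:=\Lambda^{1/p}$. Let $a_\ell$ be the mollification of $a$ at scale $\ell^{-1}$ in space and $\ell^{-p}$ in time, and define
$$
b(z):=1+\ell^\alpha a_\ell(z),\qquad \lambda(z):=\ell\,b(z)^{-\frac1q},\qquad\psi:=\log\lambda .
$$
In Case I we simply have $b\equiv1$ and $\lambda\equiv\ell$. Since $q\ge2$ in Case II, in both cases
\begin{equation}\label{eq:b}
\ell^{-\alpha}\lambda^q=\frac\Lambda b,\qquad \frac\ell b\le\lambda,\qquad\frac{\ell^2}b\le\lambda^2,\qquad \frac{\ell^{1/2}}c\le\lambda\le\ell .
\end{equation}
We only consider levels $\Lambda$ so large that $\lambda>2$ everywhere.

\begin{lemma}\label{lem:level}
There is a constant $c_0\ge1$, depending only on the data, such that
\begin{equation}\label{eq:level}
c_0^{-1}\Lambda\le H(z,\lambda(z))\le c_0\Lambda .
\end{equation}
Moreover, $|D\psi|\le c\lambda$, $|D^2\psi|\le c\lambda^2$ and $|\psi_t|\le c\Lambda$.
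\end{lemma}
\begin{proof}
Let $\tilde a\ge0$ be any number with $|\tilde a-a(z)|\le c\ell^{-\alpha}$. Since also $|a_\ell-a|\le c\ell^{-\alpha}$, the quantities $1+\ell^\alpha\tilde a$ and $b(z)$ are comparable. As $b^{-1}\le b^{-p/q}\le1$, we get
\begin{equation}\label{eq:level2}
\frac\Lambda c\le\lambda^p+\tilde a\lambda^q=\Lambda\left(b^{-\frac pq}+\frac{\ell^\alpha\tilde a}b\right)\le c\Lambda .
\end{equation}
This contains \eqref{eq:level}. The other bounds follow from \eqref{eq:b} and the standard estimates $|Db|\le c\ell$, $|D^2b|\le c\ell^2$ and $|b_t|\le c\ell^p$.
\end{proof}

Fix a time $t$ and let $\Sigma:=\{(x,\xi):\lambda(x,t)/2<|\xi|<3\lambda(x,t)\}$. Let $\cB:\mt\times\mr^n\to\mr^n$ be continuous, and monotone in $\xi$. For $K\ge1$, we say that $\cB$ is \emph{$K$-admissible} if on $\Sigma$
\begin{equation}\label{eq:adm}
\partial_\xi\cB\,e\cdot e\ge\frac{\Lambda}{K\lambda^2}|e|^2\quad(e\in\mr^n),\qquad|D_x\partial_\xi\cB|\le\frac{K\Lambda}\lambda,\qquad|D_x^2\cB|\le K\Lambda\lambda,
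\end{equation}
and, in Case II only,
\begin{equation}\label{eq:adm2}
|\partial_\xi\cB|+\lambda|\partial_\xi^2\cB|\le\frac{K\Lambda}{\lambda^2}.
\end{equation}
The derivatives which appear are required to be continuous on $\Sigma$. By Lemma \ref{lem:level}, the field $\Lambda\lambda^{-2}\xi$ is $c$-admissible.

Let $\cA_\delta$ be the mollification of $\cA$ with respect to $x$ at scale $\delta/\ell$. The next lemma is the form in which we use \eqref{eq:key}.

\begin{lemma}\label{lem:freeze}
For every $t$, the field $\cA_\delta(\cdot,t,\cdot)$ is $c_\delta$-admissible, and
$$
|\cA_\delta-\cA|\le c\delta^\alpha\frac\Lambda\lambda\qquad\text{on }\Sigma .
$$
\end{lemma}
\begin{proof}
Continuity and monotonicity are preserved by mollification. On $\Sigma$, the last two conditions in \eqref{cond:A} and the first identity in \eqref{eq:b} give
$$
|\cA_\delta-\cA|\le c\delta^\alpha\frac{\Lambda}{b\lambda},\qquad
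|D_x\partial_\xi\cA_\delta|\le c_\delta\frac{\ell\Lambda}{b\lambda^2},\qquad
|D_x^2\cA_\delta|\le c_\delta\frac{\ell^2\Lambda}{b\lambda}.
$$
By \eqref{eq:b}, these imply the asserted estimate and the upper bounds in \eqref{eq:adm}. In Case I the lower bound follows from $\partial_\xi\cA\,e\cdot e\ge\nu(2|\xi|)^{p-2}|e|^2$. In Case II, $\cA_\delta$ is the double phase field with a coefficient $\tilde a\ge0$ such that $|\tilde a-a|\le c\ell^{-\alpha}$. The lower bound and \eqref{eq:adm2} then follow from \eqref{eq:level2}.
\end{proof}

The last lemma of this section will allow us to test the equation. The subscript $\varepsilon$ denotes mollification in $x$ at scale $\varepsilon$, performed in $\Omega$ with the original field $\cA$.

\begin{lemma}\label{lem:moll}
As $\varepsilon\to0$, we have $(\sigma-G)_\varepsilon\cdot Du_\varepsilon\to(\sigma-G)\cdot Du$ in $L^1(Q)$.
\end{lemma}
\begin{proof}
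In Case I under condition (i), this follows from $\sigma\in L^{q'}_{\rm loc}$, $G\in L^{p'}_{\rm loc}$ and $Du\in L^q_{\rm loc}$.

Otherwise (ii) holds, and $\cA=\partial_\xi\cF$ with $\cF(z,\cdot)$ convex and even, and $\cF\ge\cF(z,0)=0$. Fix $(x,t)\in Q$, omit $t$ from the notation, and put $\xi:=Du_\varepsilon(x)$. Since $\varepsilon|\xi|\le cU$, we obtain from \eqref{cond:A} that
$$
|\cA(y,\xi)-\cA(x,\xi)|\le C(1+|\xi|)^{p-1}\qquad\text{for }|y-x|<\varepsilon .
$$
Convexity gives
\begin{align*}
\cF(y,\xi)&\le\sigma(y)\cdot Du(y)+\cA(y,\xi)\cdot(\xi-Du(y)),\\
|\sigma(y)\cdot\xi|&\le\sigma(y)\cdot Du(y)+\cF(y,\xi),
\end{align*}
where the second line uses that $\cF$ is even. We also have
$$
|G(y)||\xi|\le H(y,|F|)+H(y,|\xi|)\le H(y,|F|)+|\xi|^p+q\cF(y,\xi).
$$
We average these inequalities in $y$ against the mollifier. The average of $\cA(x,\xi)\cdot(\xi-Du(y))$ is zero, so Jensen's inequality yields
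$$
|(\sigma-G)_\varepsilon\cdot Du_\varepsilon|\le C\left(\sigma\cdot Du+H(\cdot,|F|)+|Du|^p+1\right)_\varepsilon .
$$
The right-hand side converges in $L^1(Q)$, and $(\sigma-G)_\varepsilon\cdot Du_\varepsilon$ converges almost everywhere. The generalized dominated convergence theorem completes the proof.
\end{proof}

\section{\bf Truncation argument}\label{sec3}
Let $\beta:=\frac{1-\alpha}2$ in Case I and $\beta:=\frac14$ in Case II. Fix an integer $m$ with $\beta(m-1)\ge p(s+1)$. Choose Lipschitz functions $\zeta_1(x)$ and $\zeta_2(t)$ with values in $[0,1]$, whose product equals $1$ on $Q_r(z_0)$ and is positive exactly on $Q$. We set $\eta_i:=\zeta_i^m$ and $\eta:=\eta_1\eta_2$. Distinguishing whether $\zeta_1\zeta_2\ge\ell^{-\beta}$ or not, we find
\begin{equation}\label{eq:eta}
|D\eta|+|\eta_t|\le C\left(\ell^\beta\eta+\Lambda^{-s-1}\right).
\end{equation}
The function $\Phi(w):=k^{-2}\left(e^{k|w|}-1-k|w|\right)$ is even, strictly convex and of class $C^2$. It satisfies
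\begin{equation}\label{eq:Phi}
\Phi''(w)=e^{k|w|}=1+k|\Phi'(w)|,\qquad k^2\Phi(w)\le k|\Phi'(w)|\le\Phi''(w)\one_{\{w\ne0\}} .
\end{equation}
Consider the convex sets
$$
\cK(t):=\left\{\tilde v\in W^{1,\infty}(\mt):|D\tilde v|\le\lambda(\cdot,t)\text{ a.e.}\right\}.
$$
By Lemma \ref{lem:level},
\begin{equation}\label{eq:Kt}
\cK(t')\subset e^{c\Lambda|t-t'|}\cK(t).
\end{equation}
For almost every $t\in(0,T)$, we define the truncation $v(\cdot,t)$ of $u$ at level $\Lambda$ as a minimizer of
\begin{equation}\label{eq:proj}
\cK(t)\ni\tilde v\mapsto\int_B\eta_1\Phi(u(\cdot,t)-\tilde v)\,dx .
\end{equation}
Cutting a competitor off at the heights $\pm U$ does not increase the integral. Hence, by the Arzel\`a--Ascoli theorem, there is a minimizer with $|v|\le U$, and we always take such a minimizer. Its restriction to $B$ is unique by strict convexity. Compactness, uniqueness and \eqref{eq:Kt} show that this restriction depends continuously, in the uniform norm, on $t$ and on the function $u(\cdot,t)\in L^1(B)$, among functions bounded by $U$. In particular, $v$ is measurable in $Q$.

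We set
$$
w:=u-v,\qquad f:=\eta\,\Phi'(w),\qquad d\mu:=\eta\,\Phi''(w)\one_{\{w\ne0\}}\,dz .
$$
Extended by zero, $f(\cdot,t)$ belongs to $W^{1,1}(\mt)$ for almost every $t$. Since $Dw=0$ almost everywhere in $\{w=0\}$, we have
\begin{equation}\label{eq:Df}
Df\,dz=Dw\,d\mu+\Phi'(w)D\eta\,dz,\qquad 1\le\Phi''(w)\le e^{2kU}.
\end{equation}

\begin{lemma}\label{lem:sat}
For almost every $t$,
\begin{equation}\label{eq:VI}
\int f\tilde v\,dx\le\int fv\,dx\qquad\text{for all }\tilde v\in\cK(t).
\end{equation}
In particular, $\int fv\,dx\ge0$. Moreover, $|Dv|=\lambda$ almost everywhere in $Q\cap\{w\ne0\}$.
\end{lemma}
\begin{proof}
Inequality \eqref{eq:VI} is the first order condition for \eqref{eq:proj}, multiplied by $\eta_2(t)$. Constants belong to $\cK(t)$, so $\int f\,dx=0$ and $\int fv\,dx\ge0$.

Suppose that $f(\cdot,t)\not\equiv0$, and let $\mathsf d$ be the distance on $\mt$ induced by the smooth metric $\lambda(x,t)^2|dx|^2$. Then $\cK(t)$ is the set of $1$-Lipschitz functions for $\mathsf d$. By the Kantorovich--Rubinstein theorem \cite[Theorems 1.3 and 1.14]{V}, there is a measure $\pi\ge0$ on $\mt\times\mt$ with marginals $f_+\,dx$ and $f_-\,dx$ such that
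$$
\int\mathsf d(x,y)\,d\pi=\sup_{\tilde v\in\cK(t)}\int f\tilde v\,dx=\int(v(x)-v(y))\,d\pi .
$$
Thus, for $\pi$-almost every $(x,y)$, we have $v(x)-v(y)=\mathsf d(x,y)$ and $f(x)>0>f(y)$, and $v$ is differentiable at $x$ and at $y$. In particular $x\ne y$, and $v$ decreases at unit rate along a minimizing geodesic from $x$ to $y$. This forces $|Dv|=\lambda$ at both endpoints. Hence $|Dv|=\lambda$ almost everywhere in $\{f\ne0\}$.
\end{proof}

We introduce the quantities
\begin{gather*}
S:=|Du|+\lambda,\qquad\cM:=\Lambda^{-1}\left(\cA(z,Du)-\cA(z,Dv)\right)\cdot Dw\ge0,\\
X:=\mu(Q),\qquad Y:=\int_Q\cM\,d\mu,\qquad I:=\int_Q\frac{|Dw|}\lambda\,d\mu,\qquad W:=\iint fv\,dz .
\end{gather*}
The four integrals are finite, because $Du$, $\sigma$ and $\sigma\cdot Du$ are integrable in $Q$.

Let $\kappa:=2\cdot4^qc_0^2$ and $\Lambda_j:=\kappa^j\Lambda_0$ for $j\ge0$, where $\Lambda_0$ will be chosen large. A subscript $j$ indicates that an object is taken at level $\Lambda_j$. From \eqref{eq:level} and $H(z,4\varkappa)\le4^qH(z,\varkappa)$ we get
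\begin{equation}\label{eq:four}
\lambda_j\ge4\lambda_{j-1}.
\end{equation}
By the proof of Lemma \ref{lem:sat}, $W$ is a transport cost, in which a ray of length $\rho$ is charged $\rho\lambda$. The following estimate is our substitute for the bound $\rho\lambda\le c$ of \cite{KO}.

\begin{lemma}\label{lem:cost}
For every $j\ge1$, we have $W_j\le2k^{-2}X_{j-1}$.
\end{lemma}
\begin{proof}
By \eqref{eq:four}, $4v_{j-1}(\cdot,t)\in\cK_j(t)$. The convexity of $\Phi$ and \eqref{eq:VI} give
$$
\iint\eta\,\Phi(w_{j-1})\,dz\ge\iint\eta\,\Phi(w_j)\,dz+\iint f_j(v_j-v_{j-1})\,dz\ge\frac34W_j .
$$
By \eqref{eq:Phi}, the left-hand side is at most $k^{-2}X_{j-1}$.
\end{proof}

Although $v$ is defined slice by slice, $f$ can be used as a test function.

\begin{lemma}\label{lem:energy}
We have
$$
\iint(\sigma-G)\cdot Df\,dz\le\iint|\eta_t|\Phi(w)\,dz+c\Lambda W .
$$
\end{lemma}
\begin{proof}
Let $v^\varepsilon,w^\varepsilon,f^\varepsilon$ be constructed from $u_\varepsilon$ in place of $u$. Put $g:=\eta_1\Phi'(w^\varepsilon)$ and $J(t):=\int\eta_1\Phi(w^\varepsilon(t))\,dx$. For small $\tau>0$, convexity gives
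$$
J(t-\tau)\ge J(t)+\int g(t)\left(w^\varepsilon(t-\tau)-w^\varepsilon(t)\right)dx .
$$
By \eqref{eq:Kt} and the first order condition for $v^\varepsilon(t)$,
$$
\int g(t)v^\varepsilon(t-\tau)\,dx\le e^{c\Lambda\tau}\int g(t)v^\varepsilon(t)\,dx .
$$
Since $\partial_tu_\varepsilon=\dv(\sigma-G)_\varepsilon$, it follows that
$$
\int\left(\int_{t-\tau}^t(\sigma-G)_\varepsilon\,dt'\right)\cdot Dg(t)\,dx\le J(t-\tau)-J(t)+\left(e^{c\Lambda\tau}-1\right)\int g(t)v^\varepsilon(t)\,dx .
$$
We multiply by $\eta_2(t)/\tau$, integrate in $t$ and let $\tau\to0$. As $Dg$ is bounded, we obtain
$$
\iint(\sigma-G)_\varepsilon\cdot Df^\varepsilon\,dz\le\iint\eta_t\Phi(w^\varepsilon)\,dz+c\Lambda\iint f^\varepsilon v^\varepsilon\,dz .
$$
Now let $\varepsilon\to0$. By the continuous dependence noted after \eqref{eq:proj}, $v^\varepsilon\to v$ and $w^\varepsilon\to w$ boundedly and almost everywhere in $Q$. Hence $Dv^\varepsilon\to Dv$ weakly$^*$ in $L^\infty(Q)$. Also, $(\sigma-G)_\varepsilon\to\sigma-G$ in $L^1(Q)$. Since
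$$
Df^\varepsilon=\eta\,\Phi''(w^\varepsilon)(Du_\varepsilon-Dv^\varepsilon)+\Phi'(w^\varepsilon)D\eta,
$$
these facts and Lemma \ref{lem:moll} allow us to pass to the limit in every term.
\end{proof}

\section{\bf Five gradients and Poincar\'e type inequalities}\label{sec4}
In this section we fix a time $t$ such that $f(\cdot,t)\in W^{1,1}(\mt)$ and \eqref{eq:VI} holds, and we drop it from the notation. The equation is not used here.

\subsection{\bf A five gradients inequality}
In Case I, the next lemma requires no upper bound on $\partial_\xi\cB$. This is why the ellipticity ratio never enters our estimates.

\begin{lemma}\label{lem:five}
If $\cB$ is $K$-admissible, then
$$
\int\cB(x,Dv)\cdot Df\,dx\ge-cK^3\Lambda\int fv\,dx .
$$
\end{lemma}
\begin{proof}
\textbf{Step 1: Reduction.} Mollify $\cB$ in $(x,\xi)$ at a scale $\varepsilon$ and add $\varepsilon\xi$. The resulting fields are smooth and strongly monotone, and they converge to $\cB$ locally uniformly. For small $\varepsilon$ they satisfy \eqref{eq:adm}, and \eqref{eq:adm2} in Case II, with $2K$ in place of $K$ on the set
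$$
\Sigma':=\{(x,\xi):\lambda(x)\le|\xi|\le2\lambda(x)\}.
$$
It is therefore enough to consider such a field.

Next let $M_0:=3\max\lambda$. Take a smooth function $\vartheta$ which equals $1$ on $[0,2M_0]$ and $0$ on $[3M_0,\infty)$. Take a smooth convex function $\Gamma$ with $\Gamma=0$ on $[0,M_0]$ and $\Gamma''=1$ on $[\frac32M_0,\infty)$. We replace $\cB$ by
$$
\vartheta(|\xi|)\cB(x,\xi)+K'\,\Gamma'(|\xi|)\frac{\xi}{|\xi|}
$$
with a large constant $K'$. This changes nothing for $|\xi|\le M_0$. Now $\partial_\xi\cB$ is uniformly positive definite on $\mt\times\mr^n$, and the functions $\partial_\xi\cB$, $D_x\cB$, $D_x^2\cB$, $D_x\partial_\xi\cB$ and $|\xi|\partial_\xi^2\cB$ are bounded. In the rest of the proof, $C_*$ denotes constants which may depend on $\cB$, $\lambda$ and $f$, but not on the parameter $\tau$ introduced below.

\textbf{Step 2: The resolvent.} For small $\tau>0$, let $v^\tau$ be the mollification of $v$ at scale $\tau^2$. Then
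$$
|v^\tau-v|\le C_*\tau^2,\qquad|Dv^\tau|\le(1+C_*\tau^2)\lambda .
$$
By the Browder--Minty theorem, there is a unique solution $V\in W^{1,2}(\mt)$ of
\begin{equation}\label{eq:res}
V-\tau\dv\cB(x,DV)=v^\tau\qquad\text{in }\mt .
\end{equation}
This is a uniformly elliptic scalar equation with linear growth and smooth data, so $V$ is smooth by the classical theory \cite[Chapter 4]{LU}. We claim that, for small $\tau$,
\begin{equation}\label{eq:bern}
M:=\max_{\mt}\frac{|DV|}\lambda\le M_\tau:=1+cK^3\Lambda\tau+C_*\tau^2 .
\end{equation}

We may assume that $M\ge1$. Put $P:=\frac12|DV|^2$. Differentiating \eqref{eq:res} and multiplying by $DV$, we get
\begin{equation}\label{eq:bern1}
|DV|^2-DV\cdot Dv^\tau=\tau(\mathrm J_1+\mathrm J_2),
\end{equation}
where
\begin{align*}
\mathrm J_1&:=\cB^i_{\xi_j}P_{ij}+\left(\cB^i_{\xi_jx_i}+\cB^i_{\xi_j\xi_l}V_{li}\right)P_j,\\
\mathrm J_2&:=-\cB^i_{\xi_j}V_{jl}V_{il}+V_l\,\cB^i_{x_lx_i}+V_l\,\cB^i_{x_l\xi_j}V_{ij}.
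\end{align*}
Here subscripts denote derivatives, repeated indices are summed, and the derivatives of $\cB$ are evaluated at $(x,DV)$. At a point where $M$ is attained, $\log P-2\psi$ has a maximum. At that point,
\begin{equation}\label{eq:max}
DP=2P\,D\psi,\qquad D^2P\le P\left(2D^2\psi+4D\psi\otimes D\psi\right).
\end{equation}
The global bounds of Step 1, \eqref{eq:max} and Young's inequality give $\mathrm J_1+\mathrm J_2\le C_*|DV|^2$ there. By \eqref{eq:bern1}, $(1-C_*\tau)M\le1+C_*\tau^2$. Hence $M\le2$ for small $\tau$, that is, $(x,DV)\in\Sigma'$ at the maximum point.

We can now use the admissibility bounds. In Case I, $\psi$ is constant, so $\mathrm J_1\le0$. In Case II, Lemma \ref{lem:level} and \eqref{eq:max} give $|DP|\le c\lambda^3$ and $D^2P\le c\lambda^4\,\mathrm{Id}$. Thus $\mathrm J_1\le cK\Lambda(\lambda^2+|D^2V|)$ by \eqref{eq:adm} and \eqref{eq:adm2}. In both cases,
$$
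\mathrm J_1+\mathrm J_2\le-\frac{\Lambda}{2K\lambda^2}|D^2V|^2+cK\Lambda\left(\lambda^2+|D^2V|\right)\le cK^3\Lambda\lambda^2 .
$$
Dividing \eqref{eq:bern1} by $M\lambda^2$ proves \eqref{eq:bern}.

\textbf{Step 3: Passage to the limit.} Since $V/M_\tau\in\cK(t)$, we have $\int fV\,dx\le M_\tau\int fv\,dx$ by \eqref{eq:VI}. Testing \eqref{eq:res} with $f$, we deduce that
\begin{equation}\label{eq:five1}
-\int\cB(x,DV)\cdot Df\,dx=\frac1\tau\int f(V-v^\tau)\,dx\le cK^3\Lambda\int fv\,dx+C_*\tau .
\end{equation}
Testing \eqref{eq:res} with $V-v^\tau$ gives
$$
\int|V-v^\tau|^2\,dx+\tau\int\cB(x,DV)\cdot(DV-Dv^\tau)\,dx=0 .
$$
The gradients are uniformly bounded. Hence $V-v^\tau\to0$ strongly and $DV-Dv^\tau\to0$ weakly in $L^2$ as $\tau\to0$. The second integral above is nonpositive, so strong monotonicity yields
$$
\int|DV-Dv^\tau|^2\,dx\le-C_*\int\cB(x,Dv^\tau)\cdot(DV-Dv^\tau)\,dx .
$$
The right-hand side tends to zero, because $Dv^\tau\to Dv$ in $L^2$. Thus $DV\to Dv$ boundedly and in measure, and we conclude by letting $\tau\to0$ in \eqref{eq:five1}.
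\end{proof}

\subsection{\bf A Poincar\'e type inequality}
The second lemma will control the exponential weight in $\mu$.

\begin{lemma}\label{lem:poin}
There is $\theta_0\in(0,1)$, depending only on the data, such that
$$
\int|f|\,dx\le\frac c\theta\int fv\,dx+c\theta\int\frac{|Df|}\lambda\,dx\qquad\text{for every }\theta\in(0,\theta_0].
$$
\end{lemma}
\begin{proof}
Let $\rho(x):=\theta/\lambda(x)$. By Lemma \ref{lem:level}, $|D\rho|\le c\theta\le\frac12$ if $\theta_0$ is small. Define
$$
\chi(x):=\int_{B_1}\sgn f(x+\rho(x)y)\,\varphi(y)\,dy .
$$
Changing variables and differentiating the kernel, we find $|D\chi|\le c/\rho=c\lambda/\theta$. Hence \eqref{eq:VI} gives $\int f\chi\,dx\le c\theta^{-1}\int fv\,dx$.

For any two points $x,x'$ we have $f(x)(\sgn f(x)-\sgn f(x'))\le2|f(x)-f(x')|$. Therefore
$$
\int(|f|-f\chi)\,dx\le2\int_{B_1}\varphi(y)\int_0^1\int\rho(x)\,|Df(x+\tau\rho(x)y)|\,dx\,d\tau\,dy .
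$$
The map $x\mapsto x':=x+\tau\rho(x)y$ is a diffeomorphism of $\mt$ with Jacobian at least $\frac12$, and $\rho(x)\le2\rho(x')$. So the right-hand side is at most $8\int\rho|Df|\,dx$.
\end{proof}

\section{\bf Level set inequalities}\label{sec5}
We begin with some pointwise estimates.

\begin{lemma}\label{lem:point}
Let $\varepsilon\in(0,1]$. Almost everywhere in $Q\cap\{w\ne0\}$, we have
\begin{equation}\label{eq:point}
\frac{|Dw|}\lambda\le\frac S\lambda\le c\frac{H(z,S)}\Lambda\le c(1+\cM)\qquad\text{and}\qquad\frac{|Dw|}\lambda\le\varepsilon+\frac c{\varepsilon^2}\cM .
\end{equation}
Moreover,
\begin{equation}\label{eq:tail}
\iint_{\{|Du|>2\lambda\}}\eta\left[H(z,|Du|)+\Lambda\right]dz\le c\Lambda Y .
\end{equation}
\end{lemma}
\begin{proof}
By Lemma \ref{lem:sat}, $|Dv|=\lambda$ at the points considered, so $|Dw|\le S\le|Dw|+2\lambda$. The bound for $S/\lambda$ follows from \eqref{eq:level}, since $H(z,\varkappa)/\varkappa$ increases with $\varkappa$. If $|Dw|\ge\varepsilon\lambda$, then $|Dw|/S\ge\varepsilon/3$, and \eqref{eq:mono} gives
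\begin{equation}\label{eq:point2}
H(z,S)\le c\varepsilon^{-2}\Lambda\cM .
\end{equation}
If $|Dw|\le\lambda$, then $H(z,S)\le H(z,3\lambda)\le c\Lambda$. These facts prove \eqref{eq:point}.

Almost everywhere in $\{|Du|>2\lambda\}$ we have $|Dw|>\lambda$, and hence $w\ne0$ and $\eta\,dz\le d\mu$ on this set. Thus \eqref{eq:tail} follows from \eqref{eq:point2} with $\varepsilon=1$.
\end{proof}

Distinguishing whether $|F|\le\delta S$ or not, we also see that
\begin{equation}\label{eq:G}
|G|S\le\delta^{p-1}H(z,S)+\delta^{-1}H(z,|F|)\one_{\{|F|>\delta\lambda\}} .
\end{equation}
The contributions of the datum and of the cut-off function are collected in
\begin{align*}
E&:=\frac1\Lambda\iint_{Q\cap\{|F|>\delta\lambda\}}H(z,|F|)\,dz+\frac1{\Lambda^{s+1}}\iint\left[H(z,|Du|)+1\right]dz,\\
R&:=\ell^{-\beta}(X+Y)+E .
\end{align*}

\begin{lemma}\label{lem:cut}
We have
$$
\frac1\Lambda\iint\left(|D\eta|+|\eta_t|\right)|\Phi'(w)|\left(|\sigma|+|\cA_\delta(z,Dv)|+|G|+\frac\Lambda\lambda\right)dz\le CR .
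$$
\end{lemma}
\begin{proof}
Only the set $\{w\ne0\}$ contributes. Let $|\xi|\le S$. In Case I,
$$
|\cA(z,\xi)|\le cS^{q-1}\le c\ell^{\alpha-1}S^p,
$$
while in Case II we have $|\cA(z,\xi)|\le H(z,S)/\lambda$. In both cases $1/\lambda\le c\ell^{-2\beta}$. By Lemma \ref{lem:freeze}, \eqref{eq:level} and \eqref{eq:G}, the last factor of the integrand is therefore at most
$$
C\ell^{-2\beta}\left(H(z,S)+H(z,|F|)\one_{\{|F|>\delta\lambda\}}\right).
$$
Since $|\Phi'(w)|\le C$, the term with $F$ contributes at most $CE$. By \eqref{eq:eta}, the other term contributes at most
$$
C\ell^{-\beta}\int_Q\frac{H(z,S)}\Lambda\,d\mu+\frac C{\Lambda^{s+1}}\iint\frac{H(z,S)}\Lambda\,dz .
$$
This is bounded by $CR$, in view of \eqref{eq:point} and $H(z,S)\le c(H(z,|Du|)+\Lambda)$.
\end{proof}

The next lemma is a Caccioppoli type inequality. It says that $Du$ is close to $Dv$ on average with respect to $\mu$.

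\begin{lemma}\label{lem:Y}
Let $\alpha_0:=\min\{\alpha,p-1\}$. If $\delta$ is small enough in terms of the data, then
$$
Y\le c\delta^{\alpha_0}X+c_\delta W+CR .
$$
\end{lemma}
\begin{proof}
We apply Lemma \ref{lem:five} to $\cA_\delta(\cdot,t,\cdot)$, integrate in time and combine the result with Lemma \ref{lem:energy}. This gives
$$
\iint\left(\sigma-\cA_\delta(z,Dv)-G\right)\cdot Df\,dz\le\iint|\eta_t|\Phi(w)\,dz+c_\delta\Lambda W .
$$
We insert \eqref{eq:Df}. Since $\Phi\le|\Phi'|$ and $\lambda\le\Lambda$, Lemma \ref{lem:cut} bounds all terms which contain a derivative of $\eta$. Hence
$$
Y\le\frac1\Lambda\int_Q\left(|\cA_\delta(z,Dv)-\cA(z,Dv)|+|G|\right)|Dw|\,d\mu+c_\delta W+CR .
$$
By Lemma \ref{lem:freeze}, \eqref{eq:G}, \eqref{eq:point} and the bound $\Phi''(w)\le e^{2kU}$, the first term on the right is at most $c\delta^{\alpha_0}(X+Y)+CE$. For small $\delta$ we can absorb $c\delta^{\alpha_0}Y$.
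\end{proof}

In the opposite direction, the measure $\mu$ is controlled by $Y$ and by the previous level.

\begin{lemma}\label{lem:X}
If $k\ge N/\theta_0$, then for every $j\ge1$
$$
X_j\le cN^3Y_j+\frac cNX_{j-1}+cY_{j-1}+CR_j .
$$
\end{lemma}
\begin{proof}
We omit the subscript $j$. Lemma \ref{lem:five} with $\cB=\Lambda\lambda^{-2}\xi$, together with \eqref{eq:Df} and Lemma \ref{lem:cut}, gives
$$
\int_Q\frac{Dv\cdot(Du-Dv)}{\lambda^2}\,d\mu\ge-cW-CR .
$$
Since $|Dv|=\lambda$ holds $\mu$-almost everywhere, we obtain the following analogue of a stopping time condition:
$$
X\le\int_Q\frac{|Du|}\lambda\,d\mu+cW+CR .
$$
We have $|Du|/\lambda\le\frac12+|Dw|/\lambda+\one_{\{|Du|>\lambda/2\}}$, and $\eta\,\Phi''(w)=\eta+k|f|$ by \eqref{eq:Phi}. Therefore
\begin{equation}\label{eq:X1}
\frac X2\le I+\iint_{\{|Du|>\lambda/2\}}\eta\,dz+k\iint|f|\,dz+cW+CR .
\end{equation}
By \eqref{eq:four} and \eqref{eq:tail} at level $\Lambda_{j-1}$, the second term on the right is at most $cY_{j-1}$. For the third one we use Lemma \ref{lem:poin} with $\theta=N/k$, and then \eqref{eq:Df} and Lemma \ref{lem:cut}:
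$$
k\iint|f|\,dz\le\frac{ck^2}NW+cNI+CR .
$$
Since $k\ge N$, Lemma \ref{lem:cost} turns \eqref{eq:X1} into
$$
X\le c_1NI+\frac cNX_{j-1}+cY_{j-1}+CR,
$$
where $c_1\ge1$ depends only on the data. Finally, $I\le\varepsilon X+c\varepsilon^{-2}Y$ by \eqref{eq:point}, and we choose $\varepsilon=1/(2c_1N)$.
\end{proof}

\begin{lemma}\label{lem:decay}
The parameters $N$, $\delta$, $k$ and $\Lambda_0$ can be chosen, in terms of the data, $s$, $r$ and $U$, so that $Z_j:=X_j+NY_j$ satisfies
$$
Z_0\le C(1+E_0)\qquad\text{and}\qquad Z_j\le\frac1{2\kappa^s}Z_{j-1}+CE_j\quad\text{for }j\ge1 .
$$
\end{lemma}
\begin{proof}
Given $N$, choose $\delta$ so small that Lemma \ref{lem:Y} holds with $c\delta^{\alpha_0}\le N^{-4}$. Then choose $k\ge N/\theta_0$ with $2c_\delta k^{-2}\le N^{-4}$. For $j\ge1$, Lemmas \ref{lem:Y} and \ref{lem:cost} give
\begin{equation}\label{eq:Y2}
Y_j\le N^{-4}(X_j+X_{j-1})+CR_j .
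\end{equation}
We insert this into Lemma \ref{lem:X}. If $N$ is large in terms of the data, the term $cN^{-1}X_j$ can be absorbed, and
$$
X_j\le\frac cNX_{j-1}+cY_{j-1}+CR_j\le\frac cNZ_{j-1}+CR_j .
$$
Using \eqref{eq:Y2} once more, we arrive at
$$
Z_j\le\frac{c_2}NZ_{j-1}+C\Lambda_0^{-\frac\beta p}Z_j+CE_j,
$$
where $c_2$ depends only on the data. For $j=0$ we have $X_0+W_0\le C$, because $u$ and $v_0$ are bounded by $U$. So Lemma \ref{lem:Y} gives
$$
Z_0\le C+C\Lambda_0^{-\frac\beta p}Z_0+CE_0 .
$$
We now fix $N\ge4c_2\kappa^s$, which determines $\delta$, $k$ and the constants $C$. Lastly, we take $\Lambda_0$ so large that $C\Lambda_0^{-\beta/p}\le\frac12$. As each $Z_j$ is finite, the lemma follows.
\end{proof}

\section{\bf Proofs of the main results}\label{sec6}
\subsection{\bf Proof of Theorems \ref{thm:I} and \ref{thm:II}}\label{sub61}
We multiply the inequalities of Lemma \ref{lem:decay} by $\Lambda_j^s=\kappa^s\Lambda_{j-1}^s$ and sum over $0\le j\le j_0$. After absorbing half of the finite sum, we let $j_0\to\infty$ and obtain
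\begin{equation}\label{eq:sum}
\sum_{j=0}^\infty\Lambda_j^sZ_j\le C+C\sum_{j=0}^\infty\Lambda_j^sE_j .
\end{equation}
If $|F(z)|>\delta\lambda_j(z)$, then $\Lambda_j\le c_0\delta^{-q}H(z,|F|)$ by \eqref{eq:level}. Since $s>1$, it follows that
$$
\sum_{j=0}^\infty\Lambda_j^{s-1}\one_{\{|F|>\delta\lambda_j\}}\le CH(z,|F|)^{s-1}.
$$
Together with $\sum_j\Lambda_j^{-1}\le2$, this yields
\begin{equation}\label{eq:sumE}
1+\sum_{j=0}^\infty\Lambda_j^sE_j\le C\iint\left[H(z,|F|)^s+H(z,|Du|)+1\right]dz .
\end{equation}

On the other hand, suppose that $H(z,|Du|)>2^qc_0\Lambda_0$, and let $j$ be the largest index with $H(z,|Du|)>2^qc_0\Lambda_j$. Then $|Du(z)|>2\lambda_j(z)$ and $H(z,|Du|)\le2^qc_0\kappa\Lambda_j$. Hence, almost everywhere in $Q$,
$$
H(z,|Du|)^s\le C+C\sum_{j=0}^\infty\Lambda_j^{s-1}H(z,|Du|)\one_{\{|Du|>2\lambda_j\}} .
$$
We multiply by $\eta$, integrate and use \eqref{eq:tail} to get
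$$
\iint_{Q_r(z_0)}H(z,|Du|)^s\,dz\le C+C\sum_{j=0}^\infty\Lambda_j^sY_j .
$$
In view of \eqref{eq:sum} and \eqref{eq:sumE}, this is the estimate of Theorem \ref{thm:I} in Case I and that of Theorem \ref{thm:II} in Case II. \qed

\subsection{\bf Proof of Theorem \ref{thm:sharp}}\label{sub62}
We construct a solution on $\mr\times\mr$ which is singular at the origin. The theorem then follows by adding dummy space variables, translating and restricting to $\Omega_T$. Put
$$
\gamma:=1-\frac\alpha{q-p}\in(0,1),\qquad\omega:=1+\gamma+(p-1)(1-\gamma)>1+\gamma .
$$
We say that a function $g$ has degree $d$ if it is smooth away from the origin and $g(\tau x,\tau^\omega t)=\tau^dg(x,t)$ for all $\tau>0$. The equation $x^2\varrho^{-2}+t^2\varrho^{-2\omega}=1$ defines a positive function $\varrho$ of degree $1$, which is nondecreasing in $|x|$ and in $|t|$. Euler's identity $x\varrho_x+\omega t\varrho_t=\varrho$ shows that $0\le t\varrho_t\le\varrho/\omega$.

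\textbf{Step 1: A potential.} We look for a function $g$ of degree $1+\gamma$ such that, away from the origin,
\begin{equation}\label{eq:pot}
g_{xx}>0\qquad\text{and}\qquad g_t\ge g_{xx}^{\,p-1}.
\end{equation}
Choose an even function $h\in C^\infty(\mr)$ with $h''>0$ and $h(y)=|y|^{1+\gamma}$ for $|y|\ge1$. For this it suffices to extend $\gamma(1+\gamma)|y|^{\gamma-1}$ to $[-1,1]$ as a smooth, positive and even function with integral $1+\gamma$ over $[0,1]$, and to integrate twice. Define
$$
g_1(x,t):=|t|^{\frac{1+\gamma}\omega}h\left(x|t|^{-\frac1\omega}\right),\qquad g_2(x,t):=t\varrho^{1+\gamma-\omega},
$$
with $g_1(x,0):=|x|^{1+\gamma}$. Since $g_1=|x|^{1+\gamma}$ for $|t|\le|x|^\omega$, both functions have degree $1+\gamma$. By homogeneity and the bound on $t\varrho_t$,
\begin{align*}
\partial_x^2g_1&\ge c^{-1}\varrho^{\gamma-1},&|\partial_tg_1|&\le c|t|^{\frac{1+\gamma}\omega-1}\one_{\{|x|^\omega\le|t|\}},\\
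|\partial_x^2g_2|&\le c\varrho^{\gamma-1},&\partial_tg_2&\ge\frac{1+\gamma}\omega\varrho^{1+\gamma-\omega}.
\end{align*}
For $\varepsilon_1,\varepsilon_2\in(0,1)$, let $g(x,t):=g_1(x,\varepsilon_1t)+\varepsilon_2g_2(x,t)$. We have $\varrho(x,\varepsilon_1t)\le\varrho(x,t)$, and $\varrho$ is comparable to $|t|^{1/\omega}$ on $\{|x|^\omega\le|t|\}$. Therefore
$$
g_{xx}\ge\left(c^{-1}-c\varepsilon_2\right)\varrho^{\gamma-1},\qquad g_t\ge\left(\frac{1+\gamma}\omega\varepsilon_2-c\varepsilon_1^{\frac{1+\gamma}\omega}\right)\varrho^{1+\gamma-\omega}.
$$
Both are positive if we take first $\varepsilon_2$ and then $\varepsilon_1$ small. By the choice of $\omega$, the quotient $g_t/g_{xx}^{\,p-1}$ has degree $0$, so it has a positive lower bound. Replacing $g(x,t)$ by $g(x,Mt)$ with a large $M$, we obtain \eqref{eq:pot}.

\textbf{Step 2: The solution.} Set
$$
u:=g_x,\qquad a:=\left(g_t-g_{xx}^{\,p-1}\right)g_{xx}^{\,1-q}\ge0,
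$$
and let both vanish at the origin. They have degrees $\gamma$ and $(1-\gamma)(q-p)=\alpha$, respectively, so they are continuous and locally bounded. Moreover,
$$
|a_x|\le c\varrho^{\alpha-1}\le c|x|^{\alpha-1},\qquad|a_t|\le c\varrho^{\alpha-\omega}\le c|t|^{\frac\alpha\omega-1}.
$$
Hence $a$ is H\"older continuous with exponent $\alpha$ in $x$ and $\alpha/\omega$ in $t$. If $p\ge2$, then $\omega=2+(p-2)(1-\gamma)\le p$, and so $a\in C^{\alpha,\frac\alpha p}$ on bounded sets.

The function $u_x=g_{xx}$ is comparable to $\varrho^{\gamma-1}$. Thus $|u_x|^d$ is integrable near the origin if and only if $d(1-\gamma)<1+\omega$. This holds for $d=q$, because $q(1-\gamma)=\alpha+\omega-2\gamma$, and it fails for large $d$. Finally, $g_x$, $g_{xx}$ and $g_t$ are locally integrable and are the weak derivatives of $g$. Consequently,
$$
u_t=\partial_xg_t=\partial_x\left(u_x^{\,p-1}+a\,u_x^{\,q-1}\right)
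$$
in the sense of distributions on $\mr\times\mr$. Since $u_x>0$, this is \eqref{eq:dp} with $F=0$. \qed

\end{document}
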